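# Differential operators on arrangements: Noetherianity, and freeness in every order for Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ring of differential operators on any hyperplane arrangement in characteristic zero is finitely generated and Noetherian. On any finite union of linear subspaces it is finitely generated and right Noetherian. We also prove that every finite Coxeter arrangement is $m$-free for every $m$, and we characterize, in every dimension, the arrangements that are $m$-free for large $m$.

## 1. Introduction

Let $K$ be a field of characteristic zero and $V=K^\ell$. Let $S=K[x_1,\dots,x_\ell]$, with graded maximal ideal $\mathfrak m$, and let $\mathscr D$ be the Weyl algebra of $S$. For an affine variety $Z$, let $\mathscr D(Z)$ be Grothendieck's ring of differential operators. If $Z$ is singular, this ring may be neither finitely generated nor Noetherian [BGG].

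To study it for a central arrangement $\mathcal A$ of $n$ hyperplanes $H=\ker\alpha_H$, Holm [Ho1, Ho2] introduced the modules
$$D^{(m)}(\mathcal A)=\Big\{\theta\in\bigoplus_{|a|=m}S\partial^a:\ \theta(QS)\subseteq QS\Big\},\qquad Q=\prod_H\alpha_H .$$
The arrangement is *$m$-free* if this $S$-module is free. For $m=1$ this is the usual freeness. By Holm's criterion (see [AN, §2]), restricting operators to $S_m$ gives
$$D^{(m)}(\mathcal A)\cong\{\phi\in\operatorname{Hom}_K(S_m,S):\ \phi(\alpha_HS_{m-1})\subseteq\alpha_HS\text{ for all }H\}.\tag{1}$$

### The ring of differential operators

Holm [Ho2] proved finite generation for generic arrangements. Nakashima [N1] proved Noetherianity for $\ell=2$ and recorded it as open in higher dimension, even for generic arrangements. See [CM] for curves in general. For unions of coordinate subspaces, Tripp [Tr] proved right Noetherianity and showed that left Noetherianity can fail. We settle the general case.

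**Theorem A.** *Let $Z\subseteq K^\ell$ be a finite union of affine-linear subspaces, with its reduced structure. Then $\mathscr D(Z)$ is a finitely generated, right Noetherian $K$-algebra. If $Z$ is a union of hyperplanes, then $\mathscr D(Z)$ is also left Noetherian.*

### Coxeter arrangements

Coxeter arrangements are $1$-free by K. Saito's theorem. Nakashima proved that types $A$, $B$ and $D$ are $2$-free [N2], and that $A_3$ and $B_3$ are $m$-free for all $m$ [N3].

**Theorem B.** *Let $\mathcal A$ be the complexified reflection arrangement of a finite Coxeter group. Then*
$$J=\bigcap_{H\in\mathcal A}\big(\alpha_H(x),\alpha_H(y)\big)\subseteq\mathbb C[x,y]$$
*is a free $\mathbb C[x]$-module, and $\mathcal A$ is $m$-free for every $m$.*

Freeness is unaffected by field extension, so the theorem holds over any field of definition.

The link between the two assertions is a duality, Lemma 3.1, which appears not to have been noticed. Freeness of $J$ is Haiman's theorem in type $A$ [Ha]. For Weyl groups it follows from Kivinen's work on affine Springer fibers [Ki], which uses [GKM]; see also [BL]. Our proof is uniform and includes $H_3$ and $H_4$, which have no affine Springer fibers. It does not give a formula for the exponents.

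### Large orders

Holm asked whether every arrangement is $m$-free for large $m$. This holds for generic arrangements [NOS] and for $\ell\le3$ [Ho1, N3], but fails for $\ell\ge4$ [AN]. For a flat $X$, that is, an intersection of hyperplanes of $\mathcal A$, put $\mathcal A_X=\{H\in\mathcal A:H\supseteq X\}$.

**Theorem C.** *Let $\mathcal A$ be essential and let $m\ge n-\ell+1$. Then $\mathcal A$ is $m$-free if and only if $\mathcal A_X$ is $j$-free for every flat $X\neq0$ and every $j\geq 0$. In particular, $m$-freeness is independent of $m$ in this range.*

Generic arrangements show that the bound is sharp [NOS]. The proof gives a decomposition of $D^{(m)}(\mathcal A)$ for all $m$ and $\ell$, extending the one in [N3] for $\ell=3$ and $m\ge n-2$.

The three proofs are independent of each other.

## 2. Proof of Theorem A

### 2.1. Reduction to a subring of the Weyl algebra

Let $\mathcal L$ be a finite set of linear subspaces of $V$ that contains $V$ and is closed under intersection. Write $I_Y$ for the ideal of $Y$, and put
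$$R=R(\mathcal L)=\{\theta\in\mathscr D:\theta(I_Y)\subseteq I_Y\text{ for all }Y\in\mathcal L\}.$$
Grade $\mathscr D$ by *weight*, with $x_i$ of weight $1$ and $\partial_i$ of weight $-1$.

**Theorem 2.1.**

- (a) *$R$ is a finitely generated algebra.*
- (b) *The weight spaces of $R/\mathfrak mR$ are finite-dimensional and vanish in sufficiently large weight.*
- (c) *$R$ is right Noetherian.*

*Deduction of Theorem A.* Suppose first that $Z$ is a union of linear subspaces, with ideal $I$. By [MR, 15.5.13],
$$\mathscr D(Z)=\{\theta\in\mathscr D:\theta(I)\subseteq I\}/I\mathscr D.$$
An operator preserving $I$ preserves each minimal prime $\mathfrak q$ of $I$. Indeed, choose $g\notin\mathfrak q$ with $g\mathfrak q\subseteq I$, and use $g\theta(f)=\theta(gf)-[\theta,g](f)$ and induction on the order. It therefore preserves sums of minimal primes too. Hence $\mathscr D(Z)=R(\mathcal L)/I\mathscr D$, where $\mathcal L$ consists of $V$ and all intersections of components of $Z$.

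For hyperplanes, $R=\mathscr D\cap Q\mathscr DQ^{-1}$. As observed in [N1], this ring has the anti-automorphism $\theta\mapsto Q\theta^tQ^{-1}$, where $\theta^t$ is the formal adjoint. So it is also left Noetherian.

In the affine case, place $Z$ in the hyperplane $x_0=1$ of $K^{\ell+1}$ and take the cone over it. Inverting $x_0$ in the ring of differential operators of the cone gives $\mathscr D(Z)\otimes\mathscr D(\mathbb G_m)$. Finite generation and one-sided Noetherianity pass to this Ore localization, and from a tensor product to its factors. ∎

### 2.2. Symbols and the inductive setup

Identify $\theta=\sum f_a\partial^a$ with its total symbol $\sum f_a\xi^a\in S\otimes\operatorname{Sym}V$. Write $\theta|_Y$ for the result of restricting the coefficients $f_a$ to $Y$. Then
$$\theta(I_Y)\subseteq I_Y\iff\theta|_Y\in K[Y]\otimes\operatorname{Sym}Y.\tag{2}$$
To see this, choose coordinates $(x',x'')$ with $I_Y=(x')$, apply $\theta$ to $(x')^bg(x'')$ for $b\ne0$, and restrict to $Y$.

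By (2), $R$ is bigraded by the degrees in $x$ and $\xi$. It is also closed under the *commutative* product of symbols. Let $R^{(m)}$ be its part of $\xi$-degree $m$, a finitely generated left $S$-module.

We prove Theorem 2.1 by induction on $\ell$, the case $\ell=0$ being trivial. Suppose the smallest member $X_0$ of $\mathcal L$ is nonzero. Then (2) gives $R\cong R'\otimes\mathscr D(X_0)$, where $R'$ is the ring of the induced family in $V/X_0$. Properties (a) and (b) follow from those of $R'$, and (c) follows from the Hilbert basis theorem for Ore extensions.

So assume $0\in\mathcal L$. For $0\ne X\in\mathcal L$, put
$$R_X=R(\{Y\in\mathcal L:Y\supseteq X\}),\qquad \mathfrak p_X=\bigcap_{Y\in\mathcal L,\ Y\not\supseteq X}I_Y,\qquad T_X=R_X\cap\mathfrak p_X\mathscr D.$$
By the preceding paragraph, $R_X$ satisfies (a), (b) and (c).

The space $T_X$ is bigraded, and consists of the operators in $R_X$ that send $S$ into $\mathfrak p_X$. Thus $T_X\subseteq R\subseteq R_X$. Moreover, $T_X$ is a right ideal of $R_X$ and a two-sided ideal of $R$.

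Choose a homogeneous $f\in\mathfrak p_X$ and $v\in X$ with $f(v)\ne0$. Then $\partial_v\in R_X$, and $(\operatorname{ad}\partial_v)^{\deg f}(f)$ is a nonzero scalar. Hence
$$1=\sum_i a_ib_i\quad\text{for some }a_i\in R_X,\ b_i\in T_X,\qquad\text{and so}\qquad R_X=\sum_i a_iR.\tag{3}$$

### 2.3. The key lemma

Put $T=\sum_{X\neq0}T_X$ and $\varepsilon=\sum x_i\partial_i$.

**Lemma 2.2.** *For all large $m$ we have $R^{(m)}\subseteq T$. Moreover, $b(\varepsilon)\in T$ for some nonzero polynomial $b$.*

*Proof.* We first use the commutative product, for which $T$ is also an ideal of $R$. Let
$$N_d=\{\theta\in R:\theta|_X=0\text{ for all }X\in\mathcal L\text{ with }\dim X\le d\}.$$
Let $d\geq1$ and $\theta\in N_{d-1}$, and let $X\in\mathcal L$ have dimension $d$. The zero set of $\mathfrak p_X$ in $X$ is a union of smaller members of $\mathcal L$, so the coefficients of $\theta$ vanish on it. By (2) and the Nullstellensatz, for large $N$,
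$$\theta^N|_X\in\mathfrak p_XK[X]\otimes\operatorname{Sym}X.$$
Lift this to $\theta_X\in\mathfrak p_X\otimes\operatorname{Sym}X\subseteq T_X$. The lift vanishes on every other member of $\mathcal L$ of dimension at most $d$. Therefore $\theta^N-\sum_{\dim X=d}\theta_X\in N_d$.

This shows $N_{d-1}\subseteq\sqrt{T+N_d}$. Since $N_\ell=0$, we get $N_0\subseteq\sqrt T$. In particular $(\sum x_i\xi_i)^m\in T$ for all large $m$. This is the symbol of $m!\binom{\varepsilon}{m}$, which proves the second assertion.

Now use composition of operators. For $\theta\in R^{(m)}$, the operator $\theta\binom\varepsilon m$ lies in $T$, kills $S_{<m}$, and agrees with $\theta$ on $S_m$. Its component of $\xi$-degree $m$ is therefore $\theta$. Since $T$ is bigraded, $\theta\in T$. ∎

### 2.4. Proof of Theorem 2.1

The way we use (3) comes from the theory of idealizers [Ro]. We also need two facts about an ideal $\mathfrak a\subseteq S$.

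- **(F1)** If $\theta$ has order at most $r$, then $\theta\mathfrak a^{r+1}\subseteq\mathfrak a\theta S$ in $\mathscr D$. This follows by expanding a vanishing $(r+1)$-fold commutator.
- **(F2)** For a ring $R'\supseteq S$, the right module $R'/\mathfrak aR'$ has a finite filtration whose factors are quotients of modules $R'/\mathfrak qR'$, with $\mathfrak q\supseteq\mathfrak a$ prime. This follows by tensoring a prime filtration of $S/\mathfrak a$ with $R'$. The graded version holds with shifts.

*Proof of (a).* Since $R_X$ is right Noetherian, $T_X=\sum t_jR_X$ for finitely many $t_j$. Include the $b_i$ of (3) among them. Let $g$ run over a finite set of algebra generators of $R_X$. For any word $w$ in these generators,
$$t_jgw=\sum_i(t_jga_i)(b_iw).$$
By induction on word length, $T_X$ lies in the subalgebra generated by the finitely many elements $t_j$ and $t_jga_i$ of $R$. By Lemma 2.2, $R$ is the sum of the $T_X$ and a finitely generated left $S$-module. This proves (a).

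*Proof of (b).* The right $R_X$-module $T_X/\mathfrak mT_X$ has finitely many homogeneous generators. By (F1), each is killed by a power of $\mathfrak m$. By (F2), the module has a finite filtration by quotients of shifts of $R_X/\mathfrak mR_X$, so it has the property in (b). By Lemma 2.2, the images of these modules span a subspace of finite codimension in $R/\mathfrak mR$.

*Proof of (c).* We show by induction on $\dim X$ that the right module $R/I_XR$ is Noetherian for each $X\in\mathcal L$. The case $X=V$ is (c).

**The case $X=0$.** Put $M=R/\mathfrak mR$. Its weight space $M_0$ is finite-dimensional, so $c(\varepsilon)\in\mathfrak mR$ for some polynomial $c\ne0$. If $\theta\in R$ has weight $w$, then
$$\theta\,c(\varepsilon+w)=c(\varepsilon)\theta\in\mathfrak mR.$$
Thus $c(\varepsilon+w)$ kills $M_w$. The polynomials $b(z)$ and $c(z+w)$ are coprime for all but finitely many integers $w$. So $M$ is a torsion $K[\varepsilon]$-module, and by (b) its $b$-power torsion is finite-dimensional.

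Let $N\subseteq M$ be a submodule. By primary decomposition over $K[\varepsilon]$, the space $N/Nb(\varepsilon)$ is finite-dimensional. Hence so is $N/NT$.

Let $\widetilde N\subseteq R$ be the preimage of $N$. For each $Y\neq0$ in $\mathcal L$, the product $\widetilde NT_Y$ is a right ideal of $R_Y$. It is finitely generated over $R_Y$, and hence over $R$ by (3). Thus $NT$ is finitely generated, and so is $N$.

**The case $X\ne0$.** Call a right $R$-module *small* if it has finitely many generators, each killed by a power of $I_X+\mathfrak p_X$. A prime containing this ideal contains $I_{X\cap Y}$ for some $Y\in\mathcal L$ with $Y\not\supseteq X$. By (F2) and induction, small modules are Noetherian.

In the exact sequence
$$T_X/I_XT_X\longrightarrow R/I_XR\longrightarrow R/(I_XR+T_X)\longrightarrow0,$$
the last module is small. It remains to show that every $R$-submodule $N$ of $T_X/I_XT_X$ is finitely generated.

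The module $T_X/I_XT_X$ is Noetherian over $R_X$. Hence $NR_X=\sum u_jR_X$ for finitely many $u_j\in N$. Put $N'=\sum u_jR$. By (3), the elements $u_ja_i$ generate $NR_X/N'$ over $R$. By (F1), they are killed by a power of $I_X$. Also by (F1), for large $r$,
$$u_ja_i\mathfrak p_X^{\,r}\subseteq u_j\mathfrak p_XR_X\subseteq u_jR\subseteq N'.$$
So $NR_X/N'$ is small. Its submodule $N/N'$ is therefore finitely generated, and so is $N$. ∎

## 3. Proof of Theorem B

We first prove a freeness statement for invariants, using birational geometry. We then quantize these invariants in characteristic $p$ and recover $J$ as a direct summand. Passing through characteristic $p$ in this way is an idea of Bezrukavnikov and Kaledin [BK], developed for singular partial resolutions in [Lo, BL]. Here the quantization is constructed explicitly inside the Weyl algebra.

### 3.1. Duality

For any arrangement, put
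$$P=S[y_1,\dots,y_\ell],\qquad I_H=(\alpha_H(x),\alpha_H(y)),\qquad J^{(r)}=\bigcap_HI_H^r,\qquad J=J^{(1)}.$$
On $P$ and its subspaces, a subscript $m$ denotes the part of $y$-degree $m$.

**Lemma 3.1.** *Up to a degree shift, $D^{(m)}(\mathcal A)\cong\operatorname{Hom}_S(J_m,S)$.*

*Proof.* By (1), $D^{(m)}(\mathcal A)$ consists of the $S$-linear maps $\phi:P_m\to S$ with $\phi((I_H)_m)\subseteq\alpha_HS$ for all $H$. For such a map, $\phi/Q$ sends $J_m$ into $S$.

Conversely, given $\psi:J_m\to S$, set $\phi(f)=\psi(Qf)$. If $f\in (I_H)_m$, then $(Q/\alpha_H)f\in J_m$, so $\phi(f)\in\alpha_HS$. These constructions are mutually inverse. ∎

It thus suffices to prove that each $J_m$ is free.

Let $W\ne1$ be a finite Coxeter group with reflections $s_H$, acting diagonally on $P$. Identify $V$ with $V^*$ by an invariant form. Let $f_1,\dots,f_\ell\in\mathbb C[x]$ be basic invariants.

All these data are defined over a finitely generated ring $O\subset\mathbb C$, which we may enlarge finitely many times. A *reduction* is an algebraic closure $k$ of the residue field of a maximal ideal of $O$. We may assume the following.

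- The integer $|W|!$ is invertible in $O$, and each $\alpha_H$ belongs to an $O$-basis of linear forms.
- In each reduction, the form is nondegenerate and the $f_i$ are a system of parameters.
- In each reduction, the intersection lattice and the point stabilizers are the same as over $\mathbb C$. In particular, stabilizers in $V\times V$ are generated by reflections.

Over $k=\mathbb C$ or a reduction, define
$$\Lambda=k[f_1,\dots,f_\ell],\qquad A_d=(J^{(2d)})^W,\qquad \Delta=\{f\in P:wf=\det(w)f\text{ for all }w\in W\}.$$
Elements of $\Delta$ are called *alternants*. Write $\Delta^r$ for the span of products of $r$ alternants. Since $\Delta\subseteq J$, we have $\Delta^{2d}\subseteq A_d$.

### 3.2. Codimension two

**Lemma 3.2.** *For $d\geq1$, the module $A_d/\Delta^{2d}$ vanishes at every prime of $\Lambda$ of height at most $2$.*

*Proof.* It suffices to prove that $J^{(r)}=\Delta^rP$ at each point $u\in V\times V$ whose stabilizer $W'$ has rank at most $2$. Indeed, the remaining points lie over a closed subset of codimension at least $3$ in $\operatorname{Spec}\Lambda$, and $(\Delta^{2d}P)^W=\Delta^{2d}$.

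Let $f$ be an alternant for $W'$. Choose $g\in P$ congruent to $1$ to order $N$ at $u$, and to $0$ to order $N$ at the other points of $Wu$. Then
$$\sum_{w\in W}\det(w)\,w(fg)\equiv|W'|f\pmod{\mathfrak m_u^N}.$$
By Krull's intersection theorem, $f\in(\Delta P)_u$. We may therefore replace $W$ by $W'$ and discard the variables on which it acts trivially. Ranks $0$ and $1$ are immediate.

In rank $2$, let $W$ have $\nu$ reflections. The polynomial $q=x_1y_2-x_2y_1$ is an alternant. So are the coefficients of $Q(ax+by)$ as a polynomial in $a,b$. The substitution $x=\lambda z$, $y=\mu z$ gives
$$P/(q)\cong\bigoplus_i k[z_1,z_2]_i\otimes k[\lambda,\mu]_i,$$
and the images of those coefficients span $Q(z)\,k[\lambda,\mu]_\nu$.

If $f\in J^{(r)}$, its image is divisible by $Q(z)^r$, and so lies in the image of $\Delta^rP$. Write $f=g+qh$ with $g\in\Delta^rP$. Since $q$ has order exactly one along each $I_H$, we have $h\in J^{(r-1)}$. Induction on $r$ finishes the proof. ∎

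### 3.3. Freeness of the invariants

We use the following results over $\mathbb C$.

- **(G1)** On a klt variety, any finite set of exceptional divisorial valuations of discrepancy $0$ is the set of exceptional divisors of a projective birational morphism from a $\mathbb Q$-factorial variety [BCHM, Corollary 1.4.3].
- **(G2)** A klt pair with rational boundary that is projective and birational over a base has a finitely generated relative log canonical algebra and a log canonical model [BCHM, Theorem 1.2].
- **(G3)** If $D$ is a $\mathbb Q$-Cartier Weil divisor on a klt variety $\mathcal X$, then $\mathcal O(D)$ is Cohen–Macaulay [KM, Corollary 5.25]. If $\mathcal X$ is projective and birational over an affine variety and $D-K_{\mathcal X}$ is relatively nef, then $\mathcal O(D)$ has no higher cohomology [KMM, 1-2-5 and 1-2-6].
- **(G4)** A variety with symplectic singularities has finitely many symplectic leaves, which are smooth and locally closed. The symplectic form of a leaf extends to a resolution of its closure [Ka, Theorems 2.3 and 2.5].

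**Proposition 3.3.** *Over $\mathbb C$, the algebra $\mathbf A=\bigoplus_{d\ge0}A_d$ is finitely generated, and $f_1,\dots,f_\ell$ is a regular sequence on it.*

*Proof.* The variety $\mathcal Y=(V\times V)/W$ has symplectic singularities [Be]. In particular, it is klt with trivial canonical class.

Let $\mathcal Y^\circ$ be the open set where the stabilizer has order at most $2$. Its singularities are transversally of type $A_1$, and blowing them up gives a crepant resolution. There is one exceptional divisor $E_c$ for each conjugacy class $c$ of reflections. Its valuation is half the $I_H$-adic order, for $s_H\in c$.

By (G1), choose $\mathcal X'\to\mathcal Y$ extracting exactly the $E_c$, and put $E=\sum E_c$. Then
$$A_d=H^0(\mathcal X',\mathcal O(-dE)).$$
Write $\operatorname{div}(Q^2)=E+D$ with $D\geq0$. For large $N$, the pair $(\mathcal X',D/N)$ is klt, and $K_{\mathcal X'}+D/N\sim_{\mathbb Q}-E/N$. By (G2), $\mathbf A$ is finitely generated and $\mathcal X=\operatorname{Proj}\mathbf A$ is the log canonical model.

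The map $\mathcal X'\dashrightarrow\mathcal X$ extracts no divisor. It contracts no $E_c$, because over $\mathcal Y^\circ$ the algebra $\mathbf A$ is the Rees algebra of the singular locus. So $\mathcal X\to\mathcal Y$ is crepant, and $\mathcal X$ has symplectic singularities. On $\mathcal X$, the divisor $-E$ is $\mathbb Q$-Cartier and relatively ample. By (G3), $\mathcal O_{\mathcal X}(-dE)$ is Cohen–Macaulay and has no higher cohomology for $d\geq 0$. Its space of sections is $A_d$.

We claim that every component $F$ of $\{f_1=\dots=f_\ell=0\}\subseteq\mathcal X$ has dimension at most $\ell$.

The action $t\cdot(x,y)=(tx,y)$ of $\mathbb G_m$ lifts to $\mathcal X$ and fixes the image of $F$ in $\mathcal Y$ pointwise. Let $L$ be the leaf containing the generic point of $F$. It is stable under the action, and its symplectic form satisfies $t^*\omega=t\omega$. By (G4), $\omega$ extends to a resolution $\widetilde L\supseteq L$ of the closure of $L$.

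The action map $\mathbb G_m\times(F\cap L)\to\widetilde L$ is a morphism over $\mathcal Y$, and $\widetilde L$ is proper over $\mathcal Y$. By the valuative criterion, the map extends to $\mathbb P^1\times U$ for a smooth dense open subset $U\subseteq F\cap L$. Pull back $\omega$ and evaluate it on two tangent vectors $\xi,\eta$ at a point of $U$. The result is a regular function on $\mathbb P^1$ that equals $t\,\omega(\xi,\eta)$ on $\mathbb G_m$. Hence $\omega(\xi,\eta)=0$. So $U$ is isotropic in $L$, and $\dim F\le\frac12\dim L\le\ell$.

Since $\dim\mathcal X=2\ell$, the claim shows that the Koszul complex of the $f_i$ on the Cohen–Macaulay sheaf $\mathcal O(-dE)$ resolves a sheaf $\mathcal G$. Its terms have no higher cohomology, so
$$H_i(f_1,\dots,f_\ell;A_d)=H^{-i}(\mathcal X,\mathcal G)=0\qquad(i>0).\qquad∎$$

We will take $d=(p+1)/2$ in characteristic $p$, so we need a statement that is uniform in $d$.

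**Corollary 3.4.** *After enlarging $O$, the $\Lambda$-module $(A_d)_m$ is free in every reduction, for all $d\ge1$ and $m\ge0$.*

*Proof.* Choose finitely many multihomogeneous generators of $\mathbf A$, and enlarge $O$ to contain their coefficients. Let $\mathbf A'\subseteq\bigoplus_dP_O^W$ be the algebra generated by them, by $P_O^W$ in degree $0$, and by $\Delta_O^2$ in degree $1$. It is finitely generated over $O$, and $\mathbf A'\otimes_O\mathbb C=\mathbf A$.

By generic freeness, we may assume that $\mathbf A'/(f_1,\dots,f_i)$ is $O$-free for $0\le i\le\ell$. Then the sequence $f_1,\dots,f_\ell$ is regular on $\mathbf A'$ and remains regular in every reduction $k$. So $(A'_d)_m\otimes k$ is a free graded $\Lambda$-module. Its rank is that of $(P^W)_m$, because this is so over $\mathbb C$, where $Q^{2d}P^W\subseteq A_d$.

This free module maps to the torsion-free module $(A_d)_m$ computed over $k$, which has the same rank. The image contains $(\Delta^{2d})_m$. By Lemma 3.2, the map is injective and is bijective in codimension one. Since its source is free, it is an isomorphism. ∎

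### 3.4. Quantization in characteristic $p$

Fix a reduction $k$ of characteristic $p$, and put $d=(p+1)/2$. Now let $\mathscr D$ be the Weyl algebra over $k$, defined by the usual generators and relations. Its order filtration has associated graded ring $P$, and its center is $\mathcal Z=k[x^p,\partial^p]$. Raising scalars, linear forms and constant vector fields to the $p$-th power defines a $W$-equivariant ring isomorphism $\varphi:P\to\mathcal Z$.

Given $H$, use coordinates $t=\alpha_H$ and $z=(z_1,\dots,z_{\ell-1})$, with the $z_i$ linear and $s_H$-invariant. Then
$$\mathscr D/\varphi(I_H)\mathscr D=k\langle z,\partial_z\rangle\otimes\operatorname{End}_k(k[t]/(t^p)).$$
Let $\pi_H$ be the projection onto the even powers of $t$ along the odd ones. On this quotient, $s_H$ acts as conjugation by $2\pi_H-1$, so invariant operators commute with $\pi_H$. Hence
$$B=\{\theta\in\mathscr D^W:\ \theta\pi_H=0\text{ in }\mathscr D/\varphi(I_H)\mathscr D\text{ for all }H\}$$
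is a two-sided ideal of $\mathscr D^W$.

**Lemma 3.5.** $\Delta^{2d}\subseteq\operatorname{gr}B\subseteq A_d$.

*Proof.* Put $\vartheta=t\partial_t$. Each $\theta\in\mathscr D[Q^{-1}]$ has a unique Laurent expansion at $H$,
$$\theta=\sum_{j\le j_0}t^{-j}g_j(\vartheta),$$
where the $g_j$ are polynomials with coefficients in $k(z)\langle\partial_z\rangle$. For $u\in\mathbb Z$ put $[\zeta]_u=\prod_{0\le i<u}(\zeta-2i)$, which is $1$ if $u\le0$.

For integers $a,r$, say that $\theta$ has *type $(a,r)$ at $H$* if $g_j=0$ for $j\not\equiv r\pmod2$, and otherwise
$$[\vartheta-a]_{(j+r)/2}\,[\vartheta+a-1]_{(j-r)/2}\quad\text{divides }g_j.\tag{4}$$
This does not depend on the choice of $z$ or the scaling of $t$. We prove four properties.

**(i)** *If $\theta$ has type $(a,r)$ and $\theta'$ has type $(a+r,r')$, then $\theta'\theta$ has type $(a,r+r')$.*

We have $g(\vartheta)t^{-j}=t^{-j}g(\vartheta-j)$. Also, $[\zeta]_{u+u'}$ divides $[\zeta-2u]_{u'}[\zeta]_u$ in $\mathbb Z[\zeta]$ for all integers $u,u'$. Apply this to each factor of (4).

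**(ii)** *If $\theta\in\mathscr D$ has type $(a,r)$ at $H$ with $r\ge0$, then its principal symbol lies in $I_H^r$.*

Let $\tau$ be the symbol of $\partial_t$, so that $I_H=(t,\tau)$. By (4), each monomial $t^{-j}(t\tau)^\nu$ occurring in the principal symbol has $\nu\ge(j+r)/2$. Its degree in $(t,\tau)$ is $2\nu-j\ge r$.

**(iii)** *An invariant $\theta\in\mathscr D[Q^{-1}]$ lies in $B$ if and only if it has type $(0,2d)$ at every $H$.*

Only even indices $j=2i$ occur. The operator has no pole along $H$ exactly when, for each $i>0$, the polynomial $g_{2i}$ is divisible by $t^{2i}\partial_t^{2i}=[\vartheta]_i[\vartheta-1]_i$.

For $\theta\in\mathscr D$, the $2i$-th term sends $t^{2c}$ to $g_{2i}(2c)\,t^{2c-2i}$. So $\theta\pi_H=0$ means that $g_{2i}(2c)=0$ whenever $0\le c<d$ and $0\le c-i<d$.

Together, these conditions say that $g_{2i}$ is divisible by
$$[\vartheta]_i[\vartheta-1]_i\ \ (i\ge d),\qquad[\vartheta]_d[\vartheta-1]_i\ \ (0\le i<d),\qquad[\vartheta]_{i+d}\ \ (i<0).$$
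Since $2d=1$ in $k$, in each case this polynomial equals $[\vartheta]_{i+d}[\vartheta-1]_{i-d}$. That is condition (4).

**(iv)** *For every $a$, each $y$-homogeneous alternant is the principal symbol of an anti-invariant operator that has type $(a,1)$ at every $H$.*

We use Dunkl operators, as in Heckman's construction of shift operators [He]. Let $\mathcal M$ be the space of $\theta\in\mathscr D[Q^{-1}]$ such that, at every $H$, the $s_H$-even part of $\theta$ has type $(a,0)$ and the $s_H$-odd part has type $(a,1)$. It is $W$-stable and contains $1$.

The operators $t$ and $t^{-1}(\vartheta-a)$ have type $(a,1)$. The operators $t$ and $t^{-1}(\vartheta+a)$ have type $(a+1,-1)$. By (i), the condition at $H$ is therefore preserved by
$$\theta\mapsto\partial_t\circ\theta-a\,t^{-1}s_H(\theta)$$
and by left multiplication by $k(z)[[t]]$. It is also preserved by left multiplication by the $\partial_{z_i}$.

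For $H'\ne H$ we have $1/\alpha_{H'}\in k(z)[[t]]$. Since $\mathcal M$ is $W$-stable, it follows that $\mathcal M$ is stable under left multiplication by $S$ and under
$$\nabla_v\theta=\partial_v\circ\theta-a\sum_{H'}\frac{\alpha_{H'}(v)}{\alpha_{H'}}\,s_{H'}(\theta)\qquad(v\in V).$$
The map $\nabla_v$ multiplies principal symbols by the symbol of $\partial_v$. So every $y$-homogeneous element of $P$ is the principal symbol of an element of $\mathcal M$. Antisymmetrizing proves (iv).

Now (ii) and (iii) give $\operatorname{gr}B\subseteq A_d$. For the other inclusion, multiply $2d$ operators from (iv), with $a=0,1,\dots,2d-1$ from right to left. By (i) and (iii), the product lies in $B$. ∎

**Proposition 3.6.** *$B$ is a free left $\Lambda$-module.*

*Proof.* We show by induction on $m$ that $\operatorname{gr}_mB=(A_d)_m$. By Corollary 3.4 this suffices, and in the inductive step we know that $B_{\le m-1}$ is free.

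The module $B_{\le m}$ is the kernel of a $\Lambda$-linear map from the finite free module $\mathscr D^W_{\le m}$ to $\bigoplus_H\mathscr D/\varphi(I_H)\mathscr D$. The summand for $H$ is free over $S/(\alpha_H^p)$, so its associated primes over $\Lambda$ have height one. Hence $B_{\le m}$ has depth at least $2$ at each prime of height at least $2$.

Suppose $C=(A_d)_m/\operatorname{gr}_mB$ is nonzero, and localize at a minimal prime of its support. By Lemmas 3.2 and 3.5, this prime has height at least $3$. The sequence
$$0\to B_{\le m-1}\to B_{\le m}\to\operatorname{gr}_mB\to0$$
shows that $\operatorname{gr}_mB$ has depth at least $2$ there. But $C$ now has finite length and $(A_d)_m$ is free, which forces that depth to be $1$. So $C=0$. ∎

### 3.5. Recovering $J$

Let a hat denote completion of finite $\mathcal Z^W$-modules at the graded maximal ideal. The ring $\widehat{\mathcal Z}$ is local. The fiber of $\widehat{\mathscr D}$ at its closed point is $\operatorname{End}_k(U)$, where
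$$U=k[x]/(x_1^p,\dots,x_\ell^p).$$
The projection of $U$ onto its constants is a $W$-invariant idempotent. Since $p\nmid|W|$, it lifts to an idempotent $e\in\widehat{\mathscr D}^W$. The $\widehat{\mathcal Z}$-module $\widehat{\mathscr D}e$ is projective with fiber $U$. Lifting $U$ equivariantly gives a $W$-equivariant isomorphism
$$\widehat{\mathscr D}e\cong\widehat{\mathcal Z}\otimes U.$$

Modulo $\varphi(I_H)$, the idempotents $e$ and $\pi_H$ commute. The idempotent $e(1-\pi_H)$ vanishes in the closed fiber, so it is zero. Consequently, an element of $(\widehat{\mathscr D}e)^W$ lies in $\widehat B$ exactly when it vanishes modulo every $\varphi(I_H)$. That is,
$$\widehat Be\cong\big(\widehat{\varphi(J)}\otimes U\big)^W.$$

Polynomials of degree less than $|W|$ surject onto the functions on a free orbit, and they embed in $U$ because $p>|W|$. So the regular representation of $W$ is a direct summand of $U$. It follows that $\widehat{\varphi(J)}$ is a direct summand of $\widehat Be$, and hence of $\widehat B$, as a $\mathcal Z^W$-module.

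By Proposition 3.6, the central elements $f_i^p=\varphi(f_i)$ have no higher Koszul homology on $B$. The same then holds on $\widehat B$, on its summand $\widehat{\varphi(J)}$, and on the graded module $\varphi(J)$. So $f_1,\dots,f_\ell$ is a regular sequence on each $J_m$. By the Auslander–Buchsbaum formula, $J_m$ is free over $k[x]$.

Finally, fix $m$ and return to characteristic zero. Let $J_{O,m}$ be the kernel of
$$(P_O)_m\to\bigoplus_H(P_O/I_H)_m.$$
After enlarging $O$, the cokernel is $O$-free, so this kernel commutes with base change. Apply semicontinuity to the finite $O$-module $J_{O,m}/(x)J_{O,m}$. It shows that $J_m$ needs no more generators over $\mathbb C$ than in a reduction, where the number of generators equals the rank. So $J_m$ is free over $\mathbb C[x]$. With Lemma 3.1, this proves Theorem B. ∎

## 4. Proof of Theorem C

Let $\mathcal A$ be any central arrangement over $K$. For a flat $X$, including $X=V$, put $n_X=|\mathcal A_X|$ and $Q_X=\prod_{H\supseteq X}\alpha_H$. Choose a complement to $X^\perp$ in $V^*$, and let $C_X\subseteq S$ be its symmetric algebra.

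For $\mathcal B\subseteq\mathcal A$, write $\alpha_{\mathcal B}=\prod_{H\in\mathcal B}\alpha_H$. Let $G_X(\mathcal A)$ be the span of the fractions $1/\alpha_{\mathcal B}$ with $\bigcap\mathcal B=X$. The next lemma is a simple-pole version of the partial fraction decomposition of Brion and Vergne [BV].

**Lemma 4.1.** $Q^{-1}S=\bigoplus_XC_X\otimes G_X(\mathcal A)$.

*Proof.* If $\bigcap\mathcal B=X$, then $S=C_X+\sum_{H\in\mathcal B}\alpha_HS$. Induction on $|\mathcal B|$ shows that $\alpha_{\mathcal B}^{-1}S$ lies in the sum.

For directness, define $\widetilde G_X$ like $G_X(\mathcal A)$, but allow arbitrary positive exponents in the denominators. This space is stable under differentiation. If $v\notin X$ and $g\in\widetilde G_X$, then $g(x+tv)$ vanishes at $t=\infty$. So $\partial_v$ is injective on $\widetilde G_X$. Looking at the top degree in $C_X$ shows that it is injective on $C_X\otimes\widetilde G_X$.

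Suppose $\sum g_X=0$ is a nontrivial relation, and choose $X$ minimal under inclusion with $g_X\ne0$. For each other $Y$ with $g_Y\ne0$, choose $v_Y\in Y\setminus X$. A power of $\partial_{v_Y}$ kills $g_Y$. The product of these powers then kills $g_X$, contradicting injectivity. ∎

Put $N_X=Q_XG_X(\mathcal A)$ and $N_{X,H}=Q_XG_X(\mathcal A\setminus\{H\})$. These are graded spaces of polynomials of degree at most $n_X-\operatorname{codim}X$. Define the $S$-module
$$M_{X,j}=\{\phi\in\operatorname{Hom}_K((N_X)_j,S):\ \phi((N_{X,H})_j)\subseteq\alpha_HS\text{ for all }H\in\mathcal A_X\}.$$
It depends only on $\mathcal A_X$ and $j$, and it vanishes for $j>n_X-\operatorname{codim}X$.

**Theorem 4.2.** *For every $m\ge0$ there is an isomorphism of graded $S$-modules*
$$D^{(m)}(\mathcal A)\cong\bigoplus_{X,j}\Big(\frac Q{Q_X}M_{X,j}\Big)^{\oplus c(X,j)},\qquad c(X,j)=\dim\operatorname{Sym}^{\,m-j-n+n_X}(X).$$

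*Proof.* Apply Lemma 4.1 to $\mathcal A$ and to $\mathcal A\setminus\{H\}$, with the same spaces $C_X$, and multiply by $Q$. This gives
$$S=\bigoplus_X\frac Q{Q_X}\,C_X\otimes N_X,\qquad\alpha_HS=\bigoplus_X\frac Q{Q_X}\,C_X\otimes N_{X,H}.$$
So the conditions in (1) can be imposed separately on each summand, and on each element of a homogeneous basis of $C_X$.

If $H\not\supseteq X$, then $N_{X,H}=N_X$. Together, these hyperplanes require all values of $\phi$ on the summand for $X$ to be divisible by $Q/Q_X$. The remaining conditions are those defining $M_{X,j}$. ∎

*Proof of Theorem C.* Since $\mathcal A$ is essential, $n_X-\operatorname{codim}X\le n-\ell<m$ for every flat $X$. In particular, the flat $X=0$ contributes nothing to Theorem 4.2.

Suppose that $\mathcal A_X$ is $j$-free for all $X\neq0$ and all $j$. By Theorem 4.2 for $\mathcal A_X$, the module $M_{X,j}$ is a graded direct summand of $D^{(j)}(\mathcal A_X)$, so it is free. Hence $D^{(m)}(\mathcal A)$ is free.

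Conversely, suppose that $\mathcal A$ is $m$-free. Then every $\mathcal A_X$ is $m$-free, by localization [AN]. If $X\ne0$, every nonzero $M_{X,j}$ occurs in $D^{(m)}(\mathcal A_X)$ with multiplicity $\dim\operatorname{Sym}^{m-j}X>0$, so it is free. For any $i$, the module $D^{(i)}(\mathcal A_X)$ is a direct sum of shifts of modules $M_{Y,j}$ with $Y\supseteq X$. It is therefore free. ∎
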